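\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}
\title[Restriction for submanifolds of finite smoothness]{Sharp Fourier restriction for almost every submanifold of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

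\begin{abstract}
The Fourier extension operator of an $m$-dimensional $C^1$ submanifold of $\R^d$ cannot map into $L^p$ when $p\le 2d/m$. We prove that if $d\ge 2m$, then for almost every $C^2$ submanifold it is bounded on $L^p$ for all $p>2d/m$. For $d>2m$, no smooth submanifold has this property. We also find the best possible range of $L^q\to L^p$ estimates, up to the scaling line, for $C^s$ curves with $2\le s\le d$, and for $C^s$ submanifolds of any dimension and large codimension. For instance, almost every $C^2$ curve in $\R^3$ satisfies the estimate exactly when $p>6$ and $p>5q'$, while the range for the moment curve is $p>7$ and $p\ge 6q'$. In the same cases we obtain the exact exponent for $L^p$ functions with Fourier support on a $C^s$ submanifold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For an immersion $\varphi:[0,1]^m\to\R^d$ with $m<d$, let
\[
E_\varphi f(x)=\int_{[0,1]^m}f(u)\,e(x\cdot\varphi(u))\,du,\qquad e(t)=e^{2\pi i t}.
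\]
We study the following question. If $\varphi$ is only required to be of class $C^s$, what is the largest range of $(p,q)$ in which the extension estimate
\begin{equation}\label{ext}
\norm{E_\varphi f}_{L^p(\R^d)}\lesssim\norm{f}_{L^q([0,1]^m)}
\end{equation}
can hold?

By a theorem of Agranovsky and Narayanan \cite{AN}, a nonzero function with Fourier support on an $m$-dimensional $C^1$ submanifold does not belong to $L^p$ for $p\le 2d/m$. Hence \eqref{ext} requires $p>2d/m$. Stein's restriction conjecture predicts that curved hypersurfaces attain this threshold, and Zygmund \cite{Zyg} proved this in the plane. The corresponding threshold for fractal measures is attained by random Cantor sets; see Chen and Seeger \cite{CS} and {\L}aba and Wang \cite{LW}.

Smooth submanifolds of high codimension fall short of it. After work of Prestini \cite{Pre} and Christ \cite{Chr}, Drury \cite{Dru} proved \eqref{ext} for the moment curve when
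\[
p>1+\frac{d(d+1)}2\qquad\text{and}\qquad p\ge\frac{d(d+1)}2\,q'.
\]
This range is sharp \cite{ACK}. Guo, Iosevich, Zhang and Zorin-Kranich \cite{GIZZ} showed that the first condition reflects a uniqueness theorem for all functions with Fourier support on the curve, and Duan, Pham and Ryou \cite{DPR} obtained its endpoint. Cao and Pham \cite{CP} treated submanifolds of finite type. Deodhar \cite{Deo} showed that the threshold is strictly larger than $2d/m$ for every $C^d$ submanifold with $d>2m$.

These obstructions use derivatives of high order, so they leave open what happens for less regular submanifolds. The restriction theory of curves usually assumes at least $d$ derivatives; see \cite{Jes} and its references. At the other extreme, Fraser and de Orellana \cite{FO} obtained necessary conditions and sufficient conditions for nowhere differentiable Brownian surfaces. To our knowledge, no submanifold with $d>2m$ was known to attain the threshold $2d/m$, and no curve in $\R^d$, $d\ge3$, was known to satisfy \eqref{ext} outside Drury's range.

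We show that such submanifolds exist and are typical, and we determine how the best range depends on $s$.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the scales, cubes and functions under consideration, and $A\sim B$ if $A\lesssim B\lesssim A$. Lebesgue measure is denoted by $|\cdot|$, and $B_R$ is a ball of radius $R$ with arbitrary center. The exponent $p$ is finite, and $q'$ is the conjugate of $q$.

\subsection{Restriction estimates for almost every submanifold}
Let $s\ge2$, and let $k$ be the largest integer smaller than $s$. For non-integer $s$, $C^s$ is the H\"older space $C^{k,s-k}$. Put $N_j=\binom{m+j}{m}-1$ and $N=N_k$. We assume that $d>N$ and define
\[
Q=\sum_{1\le|\alpha|\le k}|\alpha|+s(d-N),\qquad p_s=1+\frac Qm,
\]
where $\alpha$ runs over multi-indices in $m$ variables. In particular,
\[
p_2=\frac{2d}m,\qquad\text{and}\qquad p_s=1+\sum_{j=1}^d\min\{j,s\}\quad\text{if }m=1.
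\]
A $C^s$ map $\varphi$ is \emph{nondegenerate} if the $N$ vectors $\partial^\alpha\varphi(u)$, $1\le|\alpha|\le k$, are linearly independent at every point. For $s=2$ this only says that $\varphi$ is an immersion. The nondegenerate maps form an open subset of $C^s([0,1]^m;\R^d)$. It contains $(\Gamma,0)$, where $\Gamma(u)=(u^\alpha)_{1\le|\alpha|\le k}$ with the linear monomials listed first.

\begin{theorem}\label{main}
Assume one of the following:
\begin{itemize}
\item[(a)] $s=2$ and $d\ge2m$;
\item[(b)] $m=1$ and $2<s\le d$;
\item[(c)] $s>2$, $d\ge m(3kN+2)$ and $(s-2)(d-N)\ge2m$.
\end{itemize}
Then almost every nondegenerate $\varphi\in C^s([0,1]^m;\R^d)$ satisfies \eqref{ext} whenever
\begin{equation}\label{range}
p>p_s\qquad\text{and}\qquad p>(p_s-1)q'.
\end{equation}
\end{theorem}

Here ``almost every'' is meant in the sense of prevalence \cite{HSY}. We construct a random map $W$ whose law has compact support in $C^s$. For every $\varphi_0\in C^s$, the probability that $\varphi_0+W$ is nondegenerate and violates the conclusion is zero. In particular, the maps satisfying the conclusion are dense among the nondegenerate maps.

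\subsection{Optimality and functions with Fourier support on a submanifold}
No $C^s$ submanifold does better than \eqref{range}, except possibly on the scaling line.

\begin{theorem}\label{optimal}
Let $s\ge2$, $d>N$, and let $\varphi\in C^s([0,1]^m;\R^d)$ be an immersion.
\begin{itemize}
\item[(i)] If $\varphi$ is injective, $g\in L^p(\R^d)$ with $1\le p\le p_s$, and $\widehat g$ is supported in $\varphi([0,1]^m)$, then $g=0$.
\item[(ii)] If \eqref{ext} holds, then $p>p_s$ and $p\ge(p_s-1)q'$. If $s$ is an integer and $d>N_s$, the second inequality is also strict.
\end{itemize}
\end{theorem}

This theorem adapts the arguments of \cite{GIZZ,DPR,CP} to finite smoothness; the main contribution of the paper is Theorem \ref{main}. Together they give the following, where for (i) we use $g=E_\varphi1$.

\begin{corollary}
Assume (a), (b) or (c).
\begin{itemize}
\item[(i)] Some compact $m$-dimensional $C^s$ submanifold of $\R^d$ supports the Fourier transform of a nonzero $L^p$ function if and only if $p>p_s$.
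\item[(ii)] If $s$ is an integer and $d>N_s$, then for almost every nondegenerate $\varphi$ the estimate \eqref{ext} holds if and only if \eqref{range} does. This applies to all curves with $s\in\{2,\dots,d-1\}$.
\end{itemize}
\end{corollary}

\begin{remark}
For curves, $p_s$ increases from $p_2=2d$ to Drury's exponent $p_d$. When $1\le s<2$ and $d\ge2m$, the best threshold for $p$ is still $2d/m$, by \cite{AN} and case (a).
\end{remark}

\begin{remark}
For fixed $m$ and $s>2$, condition (c) holds for all large $d$. We have not optimized it. We do not treat $d<2m$, which includes Stein's conjecture for hypersurfaces, or the smaller codimensions when $m\ge2$ and $s>2$. The scaling line is left open in the cases where Theorem \ref{optimal} does not exclude it.
\end{remark}

\subsection{Outline of the paper}
In Section \ref{sec2} we define $W$ as a sum of independent bumps at all dyadic scales. Random images have long been used to produce Fourier decay; see Kahane \cite{Kah} and Ekstr\"om \cite{Eks}. Decay alone does not give \eqref{range}. Instead, we use a broad--narrow decomposition in the manner of Bourgain and Guth \cite{BG} and Guth \cite{Guth2}. The narrow part is handled by an anisotropic rescaling, which produces the exponent $p_s$.

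Section \ref{sec3} estimates the broad part. In case (a), the tangent planes that violate the Brascamp--Lieb condition for a given subspace lie in a variety of codimension at least $m$. This is where $d\ge2m$ is needed. The tangent planes of a random $C^2$ submanifold visit such a variety essentially in a set of dimension zero, at every scale and location. In cases (b) and (c) we bound the expectation of an additive energy, and use independence to make the bound uniform over all scales and locations. Theorem \ref{optimal} is proved in Section \ref{sec4}.

\section{Proof of Theorem \ref{main}}\label{sec2}

Dyadic cubes are closed subcubes of $[0,1]^m$. A cube $\theta$ has center $c_\theta$ and side $\ell_\theta$, and $2\theta$ is the open concentric cube of side $2\ell_\theta$. If two dyadic cubes $\theta,\theta'$ of equal size are disjoint, then $2\theta\cap\theta'=\emptyset$. Any $n$ dyadic cubes of equal size include at least $2^{-m}n$ pairwise disjoint ones.

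Fix $\chi\in C_c^\infty((-1,1)^m)$ equal to $1$ near $[-\frac12,\frac12]^m$, and put $w(\ell)=(1+\log_2(1/\ell))^{-2}$. Let $G_\theta$ be $d\times m$ matrices, indexed by the dyadic cubes, whose entries are all independent and uniformly distributed on $[-1,1]$. Define
\[
W(u)=\sum_\theta w(\ell_\theta)\,\ell_\theta^{\,s-1}\,\chi\Big(\frac{u-c_\theta}{\ell_\theta}\Big)\,G_\theta(u-c_\theta).
\]
The cubes of side $\ell$ contribute $O(w(\ell))$ to the $C^s$ norm. Hence the series converges in $C^s$, uniformly in the $G_\theta$, and the law of $W$ has compact support. We fix $\varphi_0\in C^s$ and write $\varphi=\varphi_0+W$ and $E=E_\varphi$. The norm $\norm{\varphi}_{C^s}$ has a deterministic bound.

The theorem follows from three lemmas.

\begin{lemma}\label{local}
Assume (a), (b) or (c). Almost surely, if $\varphi$ is nondegenerate, then for all $p>p_s$ and $\e>0$,
\begin{equation}\label{eq_local}
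\int_{B_R}|Ef|^p\lesssim_\e R^\e|F|\qquad\text{whenever }R\ge1\text{ and }|f|\le\one_F.
\end{equation}
\end{lemma}

\begin{lemma}\label{decay}
Almost surely,
\begin{equation}\label{eq_decay}
|E\one_\theta(x)|\lesssim|x|^{-1/(8s)}\qquad\text{for all dyadic cubes $\theta$ and all }x\ne0.
\end{equation}
\end{lemma}

\begin{lemma}\label{removal}
Suppose that $\varphi$ satisfies \eqref{eq_decay}, and satisfies \eqref{eq_local} for some $p=p_0>2$ and all $\e>0$. Then $\int_{\R^d}|Ef|^p\lesssim\norm f_2^2$ for all $p>p_0$ and $|f|\le1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} using Lemmas \ref{local}, \ref{decay} and \ref{removal}]
The lemmas give $\norm{E\one_F}_p\lesssim|F|^{1/p}$ for every $p>p_s$. By the Marcinkiewicz interpolation theorem, $E$ is bounded from $L^{p_1}$ to $L^{p_1}$ for every $p_1>p_s$. Interpolating with the trivial bound from $L^1$ to $L^\infty$ gives \eqref{ext} for $p\ge p_1$ and $p=(p_1-1)q'$. H\"older's inequality on $[0,1]^m$ then gives the range \eqref{range}.
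\end{proof}

\subsection{Rescaling}\label{rescaling}
Split the coordinates as $\varphi=(\gamma,\psi)\in\R^N\times\R^D$, where $D=d-N$. Let $J(a)$ and $K(a)$ be the matrices with columns $\partial^\alpha\gamma(a)/\alpha!$ and $\partial^\alpha\psi(a)/\alpha!$ respectively, for $1\le|\alpha|\le k$. Suppose that $J$ is invertible on a dyadic cube $I_0$ of side $\rho_0$. For a dyadic cube $I=a+\rho[0,1]^m\subset I_0$, put $\Delta=\operatorname{diag}(\rho^{|\alpha|})$ and
\[
A_I=\begin{pmatrix}J(a)\Delta&0\\K(a)\Delta&\rho^s\,\Id\end{pmatrix},\qquad
\varphi_I(u)=A_I^{-1}\big(\varphi(a+\rho u)-\varphi(a)\big).
\]
Then $\varphi_I=(\gamma_I,\psi_I)$, where
\begin{align*}
\gamma_I(u)&=\Delta^{-1}J(a)^{-1}\big(\gamma(a+\rho u)-\gamma(a)\big),\\
\psi_I(u)&=\rho^{-s}\Big[\psi(a+\rho u)-\psi(a)-K(a)J(a)^{-1}\big(\gamma(a+\rho u)-\gamma(a)\big)\Big].
\end{align*}
With $f^I(u)=f(a+\rho u)$, we have
\begin{equation}\label{eq_scale}
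|E(f\one_I)(x)|=\rho^m|E_{\varphi_I}f^I(A_I^Tx)|,\qquad|\det A_I|\sim\rho^Q.
\end{equation}
Taylor's theorem gives $\norm{\gamma_I-\Gamma}_{C^k}\lesssim\rho^{s-k}$ and $\norm{\varphi_I}_{C^2}\lesssim1$. We call $I_0$ \emph{admissible} if $J$ is invertible on $I_0$ and $\rho_0$ is so small that
\begin{equation}\label{eq_close}
\norm{\gamma_I-\Gamma}_{C^k}\le c_0,\qquad\norm{A_I}\le1\qquad\text{for all dyadic }I\subset I_0.
\end{equation}
Here $c_0$ is a small constant depending only on $m$ and $k$. We impose the second condition through the deterministic bound for $\norm\varphi_{C^s}$, so admissibility depends only on $\gamma$.

If $\varphi$ is nondegenerate, then $[0,1]^m$ is a finite union of dyadic cubes, each admissible after some permutation of the coordinates of $\R^d$. There are countably many cubes and finitely many permutations. In proving Lemma \ref{local} we may therefore \emph{condition on the first $N$ rows of all the $G_\theta$}, fix an admissible $I_0$, and take $f$ supported in $I_0$. The maps $\gamma_I$ are then deterministic.

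For a dyadic cube $\tau$, let $G^I_\tau$ consist of the last $D$ rows of $G_{a+\rho\tau}$. If $0\notin\tau$, then $\psi(a)$ and $K(a)$ do not depend on $G_\tau^I$. This gives the following property.

\begin{itemize}
\item[(P)] Let $0\notin\tau$. Outside $2\tau$, the map $\psi_I$ and its derivative do not depend on $G^I_\tau$. Near $\tau$, the map $\psi_I$ is the sum of $w(\rho\ell_\tau)\ell_\tau^{s-1}G^I_\tau(u-c_\tau)$ and a function that does not depend on $G_\tau^I$.
\end{itemize}

\subsection{Reduction to the broad part}
Let $R$ be a large power of $2$, and let $0<\eta<\e<1$. Let $M$ be the largest power of $2$ not exceeding $R^\eta$, let $n=\lceil M^\e\rceil$, and let $\cT$ be the set of dyadic cubes of side $1/M$. Define $\Br_If(x)$ to be the $n$-th largest of the numbers
\[
|E_{\varphi_I}(f\one_\tau)(x)|,\qquad\tau\in\cT.
\]
Let $\mathcal I_R$ be the set of dyadic cubes $I\subset I_0$ of side at least $\rho_0/R$. It has $O(R^m)$ elements.

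\begin{prop}\label{broad}
Assume (a), (b) or (c), and let $p>p_s$ and $0<\e<1$. If $\eta$ is small enough, then almost surely, for all large $R$,
\[
\int_{B_R}(\Br_If)^p\lesssim R^\e|F|\qquad\text{whenever }I\in\mathcal I_R\text{ and }|f|\le\one_F.
\]
\end{prop}

The proposition is proved in Section \ref{sec3}.

\begin{proof}[Proof of Lemma \ref{local} using Proposition \ref{broad}]
Since $|Ef|\le1$, it is enough to treat countably many $p$ and $\e$, and large dyadic $R$. Let $I\in\mathcal I_R$ have side $\rho$, and let $I'$ run over its dyadic subcubes of side $\rho/M$. By \eqref{eq_scale} and the definition of $\Br_I$,
\[
|E(f\one_I)(x)|\le n\max_{I'}|E(f\one_{I'})(x)|+M^m\rho^m\Br_If^I(A_I^Tx).
\]
The set $A_I^TB_R$ lies in a ball of radius $R$. By Proposition \ref{broad},
\[
\int_{B_R}\big(\rho^m\Br_If^I(A_I^Tx)\big)^pdx\lesssim\rho^{mp-Q}R^\e\rho^{-m}|F\cap I|\le R^\e|F\cap I|,
\]
because $m(p-1)\ge Q$. Therefore
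\[
\int_{B_R}|E(f\one_I)|^p\le(2n)^p\sum_{I'}\int_{B_R}|E(f\one_{I'})|^p+CM^{mp}R^\e|F\cap I|.
\]
Starting from $I_0$, we apply this inequality $l$ times, where $l\lesssim1/\eta$ is the least integer with $M^l\ge R$. The final cubes $I$ have side $\rho\le1/R$. Since $Q\ge d$, they satisfy
\[
\int_{B_R}|E(f\one_I)|^p\lesssim R^d|F\cap I|^p\le R^d\rho^{m(p-1)}|F\cap I|\le|F\cap I|.
\]
Moreover $(2n)^{pl}\lesssim M^{\e pl}\le R^{2\e p}$. We obtain $\int_{B_R}|Ef|^p\lesssim R^{(2p+mp+1)\e}|F|$, and $\e$ is arbitrary.
\end{proof}

\subsection{Fourier decay}
In this subsection we do not condition on $\gamma$.

\begin{proof}[Proof of Lemma \ref{decay}]
Let $\lambda$ be a large power of $2$, let $|x|\sim\lambda$, and let $\tau$ be a dyadic cube of side $\ell\sim\lambda^{-1/(8sm)}$. Choose a coordinate with $|x_i|\sim\lambda$, and condition on everything except the $i$-th row of $G_\tau$. Then
\[
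E\one_\tau(x)=\int_\tau g(u)\,e(\zeta\cdot(u-c_\tau))\,du,
\]
where $g$ is fixed, $|g|=1$, and $\zeta$ is uniformly distributed on a cube of side $\sim w(\ell)\ell^{s-1}\lambda$. By Plancherel's theorem,
\[
\mathbb E|E\one_\tau(x)|^2\lesssim(w(\ell)\ell^s\lambda)^{-m}|\tau|^2\lesssim\lambda^{-3/4}|\tau|^2.
\]
Call $\tau$ \emph{large} at $x$ if $|E\one_\tau(x)|>\lambda^{-1/4}|\tau|$. This event has conditional probability $O(\lambda^{-1/4})$. For pairwise disjoint cubes $\tau_1,\dots,\tau_h$, these events are independent once we condition on all matrices other than $G_{\tau_1},\dots,G_{\tau_h}$. There are $O(\lambda^{1/8})$ cubes of side $\ell$. So the probability that some $h$ pairwise disjoint cubes are large at $x$ is $O_h(\lambda^{-h/8})$.

Take $h=16d+8$ and sum over the $O(\lambda^{2d})$ points $x\in\lambda^{-1}\Z^d$ with $|x|\sim\lambda$. By the Borel--Cantelli lemma, almost surely for all large $\lambda$, fewer than $2^mh$ cubes are large at each such point. Hence
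\[
\sum_\tau|E\one_\tau(x)|\lesssim\lambda^{-1/4}+\ell^m\lesssim\lambda^{-1/(8s)}.
\]
The left side has Lipschitz constant $O(1)$, so the bound holds for all $|x|\sim\lambda$. This proves \eqref{eq_decay} when $\ell_\theta\ge\ell$. Smaller cubes have measure at most $\ell^m$.
\end{proof}

\subsection{Removal of the factor \texorpdfstring{$R^\e$}{R epsilon}}
The next proof is a version of Tao's argument with sparse balls \cite{Tao}. We include it because our submanifolds are not smooth hypersurfaces.

\begin{proof}[Proof of Lemma \ref{removal}]
Let $|g|\le1$. The set where $|g|\sim2^{-j}$ has measure $O(2^{2j}\norm g_2^2)$. Since $p_0>2$, we can apply \eqref{eq_local} on these sets and sum to get $\int_{B_R}|Eg|^{p_0}\lesssim R^\e\norm g_2^2$. The Fourier support of $Eg$ lies in a fixed ball, so $Eg$ is its own convolution with a fixed Schwartz function. Thus, for every $1$-separated set $X$,
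\begin{equation}\label{eq_discrete}
\sum_{x\in X\cap B_R}|Eg(x)|^{p_0}\lesssim_\e R^\e\norm g_2^2.
\end{equation}

Let $|f|\le1$, $0<\lambda\le1/2$ and $0<\delta<1$. Let $X$ be a $1$-separated subset of $\{|Ef|>\lambda\}$ with $1\le\#X\le\lambda^{-p_0-2}$. We claim that
\begin{equation}\label{eq_count}
\#X\lesssim_\delta\lambda^{-p_0-\delta}\norm f_2^2.
\end{equation}
Put $K_0=8s(p_0+2+m)$, $R_0=1$ and $R_{j+1}=(R_j/\lambda)^{K_0}$, and let $l$ be a large integer. For each $x\in X$ there is $j<l$ with
\[
\#(X\cap B(x,R_{j+1}))\le(\#X)^{1/l}\,\#(X\cap B(x,R_j)).
\]
Some $j$ works for at least $\#X/l$ points. Let $\{x_i\}$ be a maximal $R_{j+1}$-separated subset of those points. Then
\begin{equation}\label{eq_sparse}
\#X\le l\,(\#X)^{1/l}\sum_i\#(X\cap B(x_i,R_j)).
\end{equation}

Let $\ell\sim\lambda/R_j$ be dyadic. On each dyadic cube $\theta$ of side $\ell$, let $g_i$ equal the average of $f\,e(x_i\cdot\varphi)$ over $\theta$. If $\ell R_j/\lambda$ is a small enough constant, then
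\[
|Ef(x_i+y)-Eg_i(y)|\le C\ell R_j\le\lambda/2\qquad\text{for }|y|\le R_j.
\]
Consider the Gram matrix of the functions $e(x_i\cdot\varphi)$ in $L^2(\theta,du/|\theta|)$. By \eqref{eq_decay}, the sum of the absolute values of the off-diagonal entries in any row is
\[
\lesssim\lambda^{-p_0-2}\,\ell^{-m}R_{j+1}^{-1/(8s)}\lesssim1.
\]
So this matrix has bounded norm, and $\sum_i\norm{g_i}_2^2\lesssim\norm f_2^2$. Applying \eqref{eq_discrete} to each $g_i$ bounds the sum in \eqref{eq_sparse} by $C_\e R_j^\e\lambda^{-p_0}\norm f_2^2$. Since $R_j\le\lambda^{-(2K_0)^l}$, we obtain \eqref{eq_count} by choosing first $l$ large and then $\e$ small.

For $\lambda$ below a constant independent of $f$, \eqref{eq_count} rules out $\#X=\lfloor\lambda^{-p_0-2}\rfloor$. It therefore holds without any assumption on $\#X$. Taking $X$ maximal gives $|\{|Ef|>\lambda\}|\lesssim\lambda^{-p_0-\delta}\norm f_2^2$ for small $\lambda$, and hence for all $\lambda<1$. Since $|Ef|\le1$, the lemma follows by integrating in $\lambda$.
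\end{proof}

\section{Estimates for the broad part}\label{sec3}

We now prove Proposition \ref{broad}, under the conditioning of Section \ref{rescaling}. In this section $E$ stands for $E_{\varphi_I}$. \emph{Exponents denoted by $C$ do not depend on $\eta$.} If $I\in\mathcal I_R$ has side $\rho$ and $\ell\gtrsim1/M$, then $w(\rho\ell)\gtrsim(\log R)^{-2}$.

We fix a function $b$ on $\R^d$ such that $b(x)\sim(1+|x|)^{-2d}$ and $\widehat b$ is supported in the unit ball. One is obtained by convolving $(1+|x|)^{-2d}$ with a nonnegative Schwartz function having such a Fourier support. We write $b_T(x)=T^{-d}b(x/T)$.

\subsection{The case \texorpdfstring{$s=2$}{s=2}}
Here $N=m$, and $\gamma_I$ is close to the identity in $C^1$. Write $x=(x',x'')\in\R^m\times\R^D$ and
\[
L_ux=D\varphi_I(u)^Tx=D\gamma_I(u)^Tx'+D\psi_I(u)^Tx''.
\]
The $m$ singular values of $L_u$ are comparable to $1$. For a subspace $V\subset\R^d$, let $\rk_\sigma(L_u|V)$ be the number of singular values of $L_u|_V$ greater than $\sigma$, as in \cite{BH}.

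Since $p>2d/m$, the number $\kappa=1-2d/(mp)$ lies in $(0,1)$. Fix an integer $r>\max\{p,2d^2/(\e\kappa)\}$ and put $\vartheta=p/(2r)$. We call points $u_1,\dots,u_r$ \emph{$\sigma$-transversal} if
\begin{equation}\label{eq_trans}
\vartheta\sum_{i=1}^r\rk_\sigma(L_{u_i}|V)\ge\dim V\qquad\text{for every subspace }V\subset\R^d.
\end{equation}

\begin{lemma}\label{transversal}
Almost surely, for all large $R$ and all $I\in\mathcal I_R$, every family of $n$ cubes in $\cT$ contains cubes $\tau_1,\dots,\tau_r$, not necessarily distinct, such that all $(u_1,\dots,u_r)\in\tau_1\times\dots\times\tau_r$ are $M^{-1}$-transversal.
\end{lemma}

\begin{lemma}\label{multilinear}
Let $0<\nu,\sigma\le1/2$, and let $\omega_1,\dots,\omega_r$ be dyadic cubes of side $\nu$ with $\sigma$-transversal centers. If $f_i$ is supported in $\omega_i$, $l\ge1$ is an integer and $B$ is a ball of radius $\nu^{-l}$, then
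\[
\int_B\prod_{i=1}^r|Ef_i|^{2\vartheta}\lesssim(C\sigma^{-mp/2})^l\prod_{i=1}^r\norm{f_i}_2^{2\vartheta}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{broad} in case (a) using Lemmas \ref{transversal} and \ref{multilinear}]
Let $\nu\sim R^{-\sqrt\eta}$ be dyadic, so that $\nu\le1/M$ for large $R$. At each $x$, apply Lemma \ref{transversal} to the $n$ cubes with the largest contributions, and divide the selected cubes into cubes of side $\nu$. Since $2\vartheta\le1$,
\[
(\Br_If)^p\le\sum_{\omega_1,\dots,\omega_r}\prod_{i=1}^r|E(f\one_{\omega_i})|^{2\vartheta},
\]
where the sum is over all tuples of dyadic cubes of side $\nu$ with $M^{-1}$-transversal centers. There are at most $\nu^{-mr}$ tuples. Choose $l\lesssim\eta^{-1/2}$ with $\nu^{-l}\ge R$. Lemma \ref{multilinear} gives
\[
\int_{B_R}(\Br_If)^p\lesssim\nu^{-mr}M^{lmp/2}|F|^{p/2}\lesssim R^{C\sqrt\eta}|F|.
\]
This suffices if $\eta$ is small.
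\end{proof}

For Lemma \ref{transversal} we use a theorem of Wongkew \cite{Won}. It states that if a real algebraic set has codimension at least $m$, then its $\delta$-neighborhood meets any unit cube in measure $O(\delta^m)$. The constant depends only on the ambient dimension and on the degrees of the defining polynomials.

\begin{proof}[Proof of Lemma \ref{transversal}]
Fix $I$ and a subspace $V$ of dimension $v\ge1$, and put $j=\lceil mv/d\rceil-1$. Then $0\le j\le m-1$. Since $d\ge2m$, we also have $v>2j$, and therefore
\begin{equation}\label{eq_codim}
(m-j)(v-j)\ge(m-j)(j+1)\ge m.
\end{equation}
Let $K_1$ be a large constant. We call the center $u$ of a cube in $\cT$ \emph{$V$-bad} if $\rk_{K_1/M}(L_u|V)\le j$.

\emph{Step 1: one point.} Let $Z_u$ be the set of $m\times D$ matrices $Y$ for which the map $x\mapsto D\gamma_I(u)^Tx'+Yx''$ has rank at most $j$ on $V$. This is a deterministic algebraic set, defined by minors of degree at most $m$. For $Y\in Z_u$, the map vanishes on some $(v-j)$-dimensional subspace $V'\subset V$. These subspaces form a manifold of dimension $j(v-j)$. For a given $V'$, the corresponding $Y$ form an affine space of codimension $m(v-j)$ if $x\mapsto x''$ is injective on $V'$, and otherwise there are none. By \eqref{eq_codim}, $Z_u$ has codimension at least $m$.

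If $u$ is $V$-bad, then $|L_ux|\le K_1|x|/M$ on a subspace $V'\subset V$ of dimension $v-j$. Since $D\gamma_I(u)$ is close to the identity and $D\psi_I(u)$ is bounded, this forces $|x''|\gtrsim|x|$ on $V'$. We can thus make $L_u$ vanish on $V'$ by changing $D\psi_I(u)^T$ by $O(1/M)$. So $D\psi_I(u)^T$ lies within $O(1/M)$ of $Z_u$.

Let $\theta\ni u$ be a dyadic cube with $0\notin\theta$ and $\ell_\theta\gtrsim1/M$, and condition on all matrices except $G^I_\theta$. By (P), $D\psi_I(u)$ is uniformly distributed on a cube of side $\gtrsim\ell_\theta(\log R)^{-2}$. By Wongkew's theorem, the conditional probability that $u$ is $V$-bad is
\begin{equation}\label{eq_onepoint}
\lesssim(\log R)^{2m}(M\ell_\theta)^{-m}.
\end{equation}

\emph{Step 2: the number of bad points.} Let $u_1,\dots,u_h$ be distinct centers. Put $u_0=0$ and $\delta_i=\min_{0\le i'<i}|u_i-u_{i'}|_\infty$, so that $\delta_i\ge1/(2M)$. Choose a dyadic cube $\theta_i\ni u_i$ of side in $(\delta_i/4,\delta_i/2]$. Then $2\theta_i$ contains none of $u_0,\dots,u_{i-1}$. In particular, the cubes $\theta_i$ are distinct and do not contain $0$.

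Condition on all matrices except $G^I_{\theta_1},\dots,G^I_{\theta_h}$. By (P), $L_{u_i}$ depends only on the first $i$ of them. Applying \eqref{eq_onepoint} for $i=h,h-1,\dots,1$ gives
\[
\mathbb P(u_1,\dots,u_h\text{ are all $V$-bad})\lesssim_h\prod_{i=1}^h(\log R)^{2m}(M\delta_i)^{-m}.
\]
For fixed $u_1,\dots,u_{i-1}$, the sum of $(M\delta_i)^{-m}$ over $u_i$ is $O_h(\log M)$. So the expected number of $h$-tuples of distinct $V$-bad centers is $O_h((\log R)^{(2m+1)h})$. Since $h$ is arbitrary, the probability that more than $M^{\e/2}$ centers are $V$-bad decays faster than any power of $R$.

Choose a set $\mathcal N$ of $O(M^{d^2})$ nonzero subspaces such that every nonzero subspace is the image of one of them under an orthogonal map within $1/M$ of the identity. By the Borel--Cantelli lemma, almost surely for all large $R$, at most $M^{\e/2}$ centers are $V$-bad, for every $I\in\mathcal I_R$ and $V\in\mathcal N$.

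\emph{Step 3: choice of the cubes.} Draw $\tau_1,\dots,\tau_r$ independently and uniformly from the given family of $n\ge M^\e$ cubes. For $V\in\mathcal N$, the probability that more than $\kappa r$ of their centers are $V$-bad is at most $2^rM^{-\e\kappa r/2}$. Since $\e\kappa r/2>d^2$, some choice avoids this event for all $V\in\mathcal N$.

Now let $\widetilde V$ be any subspace of dimension $v\ge1$, and let $V\in\mathcal N$ approximate it as above. Suppose that the center of $\tau_i$ is not $V$-bad. Since $\norm{\varphi_I}_{C^2}\lesssim1$, the singular values change by $O(1/M)$ when we replace this center by any $u_i\in\tau_i$ and $V$ by $\widetilde V$. If $K_1$ is large enough, it follows that $\rk_{1/M}(L_{u_i}|\widetilde V)\ge j+1\ge mv/d$. The left side of \eqref{eq_trans} is then at least $\vartheta(1-\kappa)r\cdot mv/d=v$.
\end{proof}

Lemma \ref{multilinear} is a quantitative form of the multilinear restriction theorems in \cite{BCT,BBFL}. We prove it by the usual induction on scales (compare \cite{Guth1}), because we need the dependence on $\sigma$. The input is the regularized Brascamp--Lieb inequality of Bennett, Carbery, Christ and Tao.

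\begin{lemma}[{\cite[Corollary 8.15]{BCCT}}]\label{BL}
Let $L_i:\R^d\to\R^m$, $1\le i\le r$, be linear surjections with $\bigcap_i\ker L_i=\{0\}$. If each $g_i$ is the convolution of a finite positive measure with $e^{-\pi|\cdot|^2}$, then
\[
\int_{\R^d}\prod_ig_i(L_ix)^\vartheta\,dx\le\Lambda\prod_i\Big(\int g_i\Big)^\vartheta,\qquad
\Lambda^2=\sup_{0<S_i\le\Id}\frac{\prod_i(\det S_i)^\vartheta}{\det(\vartheta\sum_iL_i^TS_iL_i)},
\]
where the supremum is over symmetric matrices $S_i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{multilinear}]
Let $L_i$ be the map $L_u$ at the center of $\omega_i$. By \eqref{eq_trans}, the $L_i$ have trivial common kernel.

\emph{Step 1: $\Lambda\lesssim\sigma^{-mp/2}$.} A bound of this kind is due to B\'enard and He \cite{BH}; here is a short derivation. Let $S=\vartheta\sum_iL_i^TS_iL_i$, and let $n_S(t)$ be the number of eigenvalues of $S$ that are at most $t$. Let $V_t$ be the span of the corresponding eigenvectors. On a subspace of $V_t$ of dimension $\rk_\sigma(L_i|V_t)$ we have $|L_ix|\ge\sigma|x|$, and hence
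\[
\vartheta\langle S_iL_ix,L_ix\rangle\le t|x|^2\le t\sigma^{-2}|L_ix|^2.
\]
The min-max principle and \eqref{eq_trans} give $n_S(t)\le\vartheta\sum_in_{S_i}(t/(\vartheta\sigma^2))$. Since $S_i\le\Id$ and $\vartheta\sigma^2\le1$,
\[
-\log\det S\le\int_0^1n_S(t)\frac{dt}t\le\vartheta\sum_i\Big(-\log\det S_i+m\log\frac1{\vartheta\sigma^2}\Big).
\]
Thus $\Lambda^2\le(\vartheta\sigma^2)^{-mp/2}$.

\emph{Step 2: one change of scale.} For $T\ge1$, put
\[
H_{i,T}=T^m\,|Ef_i|^2*b_T,\qquad\Phi_T=\prod_iH_{i,T}^\vartheta.
\]
The Fourier transform of $H_{i,T}$ is a measure supported on the points $\xi=\varphi_I(u)-\varphi_I(v)$ with $u,v\in\omega_i$ and $|\xi|\le1/T$. Such a point satisfies $|u-v|\lesssim1/T$ and $\xi=L_i^T(u-v)+O(\nu/T)$. So this support lies in a box centered at the origin, with $m$ sides $\sim1/T$ orthogonal to $\ker L_i$ and $d-m$ sides $\sim\nu/T$ parallel to $\ker L_i$. It follows that $H_{i,T}=H_{i,T}*\Psi$ for a function $\Psi$ with
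\[
|\Psi(y)|\lesssim T^{-d}\nu^{d-m}(1+|L_iy|/T)^{-2d}(1+\nu|y|/T)^{-2d}.
\]
Fix $z\in\R^d$. For $x\in B(z,T/\nu)$ we get $H_{i,T}(x)\lesssim g_i(L_ix)$, where
\[
g_i(t)=T^{-d}\nu^{d-m}\int H_{i,T}(y)\,(1+|t-L_iy|/T)^{-2d}(1+\nu|z-y|/T)^{-2d}\,dy.
\]
Since $b_T*b_{T/\nu}\lesssim b_{T/\nu}$,
\[
\int_{\R^m}g_i\lesssim(T/\nu)^m(H_{i,T}*b_{T/\nu})(z)\lesssim T^mH_{i,T/\nu}(z).
\]
The values of $g_i(T\,\cdot)$ on any unit ball are comparable, so this function is dominated by its convolution with $e^{-\pi|\cdot|^2}$. Lemma \ref{BL} now gives
\[
\int_{B(z,T/\nu)}\Phi_T\lesssim\Lambda T^d\,\Phi_{T/\nu}(z).
\]
If $T/\nu\le\nu^{-l}$, we integrate over $z\in B$ and obtain
\begin{equation}\label{eq_step}
T^{-d}\int_B\Phi_T\lesssim\Lambda\,(T/\nu)^{-d}\int_B\Phi_{T/\nu}.
\end{equation}

\emph{Step 3: iteration.} We have $|Ef_i|^2\lesssim H_{i,1}$, because $|Ef_i|^2$ has bounded Fourier support. Plancherel's theorem in $x'$ gives $\int|Ef_i(x',x'')|^2dx'\lesssim\norm{f_i}_2^2$ for every $x''$, and therefore $H_{i,T}\lesssim\norm{f_i}_2^2$ for all $T$. The lemma follows by applying \eqref{eq_step} with $T=1,\nu^{-1},\dots,\nu^{-(l-1)}$.
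\end{proof}

\subsection{The case \texorpdfstring{$s>2$}{s>2}}
We now assume (b) or (c), so that $k\ge2$, and we put $r=\lceil d/m\rceil$. Then $2r\le p_s$. Indeed, in case (b) we have $p_s\ge2d=2r$, and in case (c)
\[
p_s-\frac{2d}m\ge\frac{(s-2)(d-N)}m\ge2.
\]
Since $\Br_If\le1$, it is enough to estimate $\int_{B_R}(\Br_If)^{2r}$. As in \cite{Zyg,Pre,Chr}, the even exponent lets us use an $L^2$ estimate for a convolution.

Let $\boldsymbol\tau=(\tau_1,\dots,\tau_r)$ be pairwise disjoint cubes in $\cT$, none of which contains $0$. For $u_1\in\tau_1$, define
\[
\cE(u_1;\boldsymbol\tau)=R^d\,\Big|\Big\{(v_1,u_2,v_2,\dots,u_r,v_r):u_i,v_i\in\tau_i,\ \Big|\sum_{i=1}^r\big(\varphi_I(u_i)-\varphi_I(v_i)\big)\Big|\le\frac2R\Big\}\Big|.
\]

\begin{lemma}\label{energy}
Conditionally on all matrices except $G^I_{\tau_2},\dots,G^I_{\tau_r}$, the expectation of $\cE(u_1;\boldsymbol\tau)$ is $O(M^C\log R)$, uniformly in $I$, $\boldsymbol\tau$ and $u_1$.
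\end{lemma}

\begin{proof}[Proof of Proposition \ref{broad} in cases (b) and (c) using Lemma \ref{energy}]
Put $h=\lceil12m/\e\rceil$. A \emph{configuration} consists of $h$ tuples $\boldsymbol\tau^1,\dots,\boldsymbol\tau^h$ as above that have the same first cube $\tau_1$, and whose other cubes are pairwise disjoint. There are at most $M^{mrh}$ configurations. Fix a deterministic grid of $O(R^m)$ points such that for each $\tau\in\cT$ and $u\in\tau$ there is a grid point $u^*\in\tau$ with $|\varphi_I(u)-\varphi_I(u^*)|\le1/R$.

Fix $I$, a configuration and a grid point $u^*\in\tau_1$. Condition on all matrices except those attached to the cubes of the configuration other than $\tau_1$. By (P), the $h$ variables $\cE(u^*;\boldsymbol\tau^j)$ are then independent. By Lemma \ref{energy} and Markov's inequality, all of them exceed $R^{\e/2}$ with probability $O((M^CR^{-\e/2}\log R)^h)$. We sum over $I$, the configuration and $u^*$. If $\eta$ is small, the total is
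\[
\lesssim R^{2m}\big(M^{mr+C}R^{-\e/2}\log R\big)^h\lesssim R^{2m-\e h/4}\le R^{-m}.
\]
By the Borel--Cantelli lemma, the following holds almost surely for all large $R$. For every $I\in\mathcal I_R$ and every configuration, there is a partition $\tau_1=U_1\cup\dots\cup U_h$ such that
\[
\cE(u^*;\boldsymbol\tau^j)\le R^{\e/2}\qquad\text{for }u\in U_j.
\]

For large $R$ we have $n>2^mrh$. So at each $x$, the $n$ cubes with the largest contributions contain a configuration. For that configuration,
\[
(\Br_If(x))^r\le\sum_{j=1}^h|E(f\one_{U_j})(x)|\prod_{i=2}^r|E(f\one_{\tau_i^j})(x)|.
\]
The function $\one_{B_R}$ is dominated by a translate of $CR^db_R$. The Fourier transform of this majorant is $O(R^d)$ and is supported in $B(0,1/R)$. Expanding the squares and using $|f|\le\one_F$, we get
\[
\int_{B_R}|E(f\one_{U_j})|^2\prod_{i=2}^r|E(f\one_{\tau_i^j})|^2\lesssim\int_{U_j\cap F}\cE(u^*;\boldsymbol\tau^j)\,du\le R^{\e/2}|F|.
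\]
Summing over $j$ and over all configurations gives $\int_{B_R}(\Br_If)^{2r}\lesssim M^{mrh}R^{\e/2}|F|$. Since $h$ does not depend on $\eta$, this is $O(R^\e|F|)$ when $\eta$ is small.
\end{proof}

Lemma \ref{energy} rests on a deterministic estimate. For $1/R\le H\le1$, let $\Omega_H$ be the set of $(v_1,u_2,v_2,\dots,u_r,v_r)$ with $u_i,v_i\in\tau_i$ such that
\[
\max_{i\ge2}|u_i-v_i|_\infty\le H\qquad\text{and}\qquad\Big|\sum_{i=1}^r\big(\gamma_I(u_i)-\gamma_I(v_i)\big)\Big|\le\frac2R.
\]

\begin{lemma}\label{volume}
In cases (b) and (c), $|\Omega_H|\lesssim M^CH^{rm}(RH)^{-N}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{energy} using Lemma \ref{volume}]
Fix the points $u_i,v_i$, and suppose that $|u_i-v_i|_\infty>H/2$ for some $i\ge2$. By (P), the matrix $G^I_{\tau_i}$ enters $\sum_{i'}(\psi_I(u_{i'})-\psi_I(v_{i'}))$ only through the term
\[
w(\rho/M)M^{1-s}G^I_{\tau_i}(u_i-v_i).
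\]
The $D$ coordinates of this term are independent, and each has density $O(M^s/H)$. So the sum has length at most $2/R$ with probability $O((M^s/(RH))^D)$. For $H=1/R$ this bound is trivially true, with no assumption on the points. We decompose dyadically according to $\max_{i\ge2}|u_i-v_i|_\infty$. The expectation is then
\[
\lesssim R^d\sum_{\substack{1/R\le H\le1\\H\text{ dyadic}}}\Big(\frac{M^s}{RH}\Big)^D|\Omega_H|\lesssim M^C\sum_HH^{rm-d}\lesssim M^C\log R,
\]
since $N+D=d\le rm$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{volume}]
\emph{Case (b).} Here $N=k<d=r$. Take $t_i\in\tau_i$ for $1\le i\le k$. The divided differences of $\gamma_I'$ of order at most $k-1$ are averages of derivatives of $\gamma_I$ of order at most $k$. By \eqref{eq_close}, they differ from those of $\Gamma'$ by $O(c_0)$. Therefore
\[
\det\big(\gamma_I'(t_1),\dots,\gamma_I'(t_k)\big)=\big(k!+O(c_0)\big)\prod_{i<j}(t_j-t_i).
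\]
This has constant sign and absolute value $\gtrsim M^{-k^2}$. By multilinearity, the same lower bound holds if each column $\gamma_I'(t_i)$ is replaced by an average of $\gamma_I'$ over a subinterval of $\tau_i$. Hence, for $v,\tilde v\in\tau_1\times\dots\times\tau_k$,
\[
\Big|\sum_{i=1}^k\big(\gamma_I(v_i)-\gamma_I(\tilde v_i)\big)\Big|\gtrsim M^{-k^2}|v-\tilde v|.
\]
The variables $u_2,\dots,u_r,v_{k+1},\dots,v_r$ range over a set of measure $O(H^{r-k})$. Once they are fixed, $(v_1,\dots,v_k)$ lies in a set of diameter $O(M^{k^2}/R)$. This gives the bound.

\emph{Case (c).} The first $m$ coordinates of $\gamma_I$ form a bi-Lipschitz map, so $|u_1-v_1|\lesssim H$ on $\Omega_H$. Let $\mu$ be the image of the measure $H^{-m}\,du\,dv$ on $\{u,v\in[0,1]^m:|u-v|_\infty\le H\}$ under the map $(\gamma_I(v)-\gamma_I(u))/H$. Its mass is $O(1)$. We claim that
\begin{equation}\label{eq_mu}
|\widehat\mu(\xi)|\lesssim|\xi|^{-1/(3k)}\qquad\text{for }\xi\in\R^N,\ |\xi|\ge1.
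\end{equation}
Since $r-1>3kN$, this implies that the $(r-1)$-fold convolution of $\mu$ has a bounded density. For fixed $v_1$, the remaining variables then range over a set of measure $O(H^{m(r-1)}(RH)^{-N})$. As $v_1$ ranges over a set of measure $O(H^m)$, the lemma follows.

To prove \eqref{eq_mu}, put $g=\xi\cdot\gamma_I$. We first show that
\begin{equation}\label{eq_sublevel}
|\{v:|\nabla g(v)|\le\sigma|\xi|\}|\lesssim\sigma^{1/(k-1)}\qquad\text{for }0<\sigma\le1.
\end{equation}
The polynomial $\xi\cdot\Gamma$ is nonconstant and has degree at most $k$. By compactness, $[0,1]^m$ splits into $O(1)$ cubes, on each of which $|\partial_y^j(\xi\cdot\Gamma)|\gtrsim|\xi|$ for some unit vector $y$ and some $1\le j\le k$. The constants depend only on $m$ and $k$, so by \eqref{eq_close} the same holds for $g$. If $j=1$, the cube misses the set in \eqref{eq_sublevel} for small $\sigma$. If $j\ge2$, we use the standard fact that $|\phi^{(j-1)}|\ge1$ on an interval implies $|\{|\phi|\le\sigma\}|\lesssim\sigma^{1/(j-1)}$. Applying it to $\partial_yg$ on lines parallel to $y$ proves \eqref{eq_sublevel}.

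For fixed $u$, the variable $v$ ranges over a box with sides between $H$ and $2H$. Divide it into boxes with sides $\sim H|\xi|^{-2/3}$. On each small box, the phase $g/H$ differs by $O(|\xi|^{-1/3})$ from its linearization at any point $v$ of that box. The average of $e(-g/H)$ over the box is therefore
\[
\lesssim|\xi|^{-1/3}+\min\big\{1,|\xi|^{2/3}/|\nabla g(v)|\big\}.
\]
Integrating and using \eqref{eq_sublevel}, we obtain
\[
|\widehat\mu(\xi)|\lesssim|\xi|^{-1/3}+\int_{[0,1]^m}\min\Big\{1,\frac{|\xi|^{2/3}}{|\nabla g(v)|}\Big\}dv\lesssim\sigma^{1/(k-1)}+\sigma^{-1}|\xi|^{-1/3}.
\]
The choice $\sigma=|\xi|^{-(k-1)/(3k)}$ gives \eqref{eq_mu}.
\end{proof}

This completes the proof of Proposition \ref{broad}, and hence of Theorem \ref{main}.

\section{Optimality of the range of \texorpdfstring{$p$ and $q$}{p and q}}\label{sec4}

In this section $\varphi$ is an arbitrary $C^s$ immersion. Both parts of Theorem \ref{optimal} use the same boxes.

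\begin{lemma}\label{box}
For $a\in[0,1]^m$ and $0<\rho\le1$, the set $\varphi(\{|u-a|\le\rho\})$ lies in a rectangular box of volume $O(\rho^Q)$, uniformly in $a$. If $s$ is an integer and $d>N_s$, the volume can be taken to be $o(\rho^Q)$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $\R^d$ such that, for each $j\le k$, the vectors $\partial^\alpha\varphi(a)$ with $1\le|\alpha|\le j$ lie in the span of the first $N_j$ basis vectors. By Taylor's theorem, the $i$-th coordinate of $\varphi(u)-\varphi(a)$ is $O(\rho^j)$ if $N_{j-1}<i\le N_j$ with $j\le k$, and is $O(\rho^s)$ if $i>N$. These exponents add up to $Q$. If $s$ is an integer and $d>N_s$, we can also choose the last basis vector orthogonal to the derivatives of order $s$. The last coordinate is then $o(\rho^s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
(i) Since $\widehat g$ has compact support, $g\in L^{p_s}$, and we may take $p=p_s>2$. By a smooth partition of unity in frequency, we may assume that $\widehat g$ is supported in $\varphi(\omega)$, where $\omega$ is a small cube on which the first $m$ coordinates of $\varphi$ form a bi-Lipschitz map.

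As in \cite{DPR}, we cut the Fourier support using only these coordinates. Choose $\phi\in C_c^\infty(\R^m)$ with $\sum_{j\in\Z^m}\phi(\cdot-j)=1$. Let $P_j$ be the Fourier multiplier with symbol $\phi(\xi'/\rho-j)$, where $\xi'=(\xi_1,\dots,\xi_m)$. Only $O(\rho^{-m})$ of the functions $P_jg$ are nonzero. By Lemma \ref{box}, each has Fourier support in a box of volume $O(\rho^Q)$. Bernstein's and H\"older's inequalities give
\begin{equation}\label{eq_unique}
\norm g_\infty\lesssim\rho^{Q/p}\sum_j\norm{P_jg}_p\lesssim\rho^{(Q-m(p-1))/p}\Big(\sum_j\norm{P_jg}_p^p\Big)^{1/p},
\end{equation}
and the power of $\rho$ is zero.

The map $f\mapsto(P_jf)_j$ is bounded from $L^p$ to $\ell^p(L^p)$ uniformly in $\rho$, by interpolation between the exponents $2$ and $\infty$. If $\widehat f\in C_c^\infty$, then $\norm{P_jf}_\infty\lesssim\rho^m$, so
\[
\sum_j\norm{P_jf}_p^p\lesssim\rho^{m(p-2)}\sum_j\norm{P_jf}_2^2\longrightarrow0\qquad\text{as }\rho\to0.
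\]
Such $f$ are dense in $L^p$. Hence the right side of \eqref{eq_unique} tends to zero, and $g=0$.

(ii) Let $\theta$ be a cube on which $\varphi$ is injective. The function $E_\varphi\one_\theta$ is nonzero and has Fourier support in $\varphi(\theta)$. So \eqref{ext} and part (i) imply $p>p_s$.

For the second condition we use Knapp's example. Let $\theta$ have side $\sim\rho$, and let $v(\rho)$ be the volume of the box from Lemma \ref{box}. Then $|E_\varphi\one_\theta|\gtrsim\rho^m$ on a dual box of volume $\sim v(\rho)^{-1}$. Hence \eqref{ext} implies
\[
\rho^{m/q'}\lesssim v(\rho)^{1/p}.
\]
Since $v(\rho)\lesssim\rho^Q$, letting $\rho\to0$ gives $p\ge(Q/m)q'=(p_s-1)q'$. If $v(\rho)=o(\rho^Q)$, equality is impossible.
\end{proof}

\end{document}
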